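\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Sol}{\mathcal S}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\title{\textbf{The BPS spectrum of a holomorphic cubic differential}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of the primitive BPS spectrum of a generic holomorphic cubic differential on a closed Riemann surface of genus $g\geq2$. We first show that the spectral network has no cancellations: up to an explicit sign, the Gaiotto-Moore-Neitzke invariant of a primitive class is the number of trivalent geodesic trees in that class. This also holds for polynomial cubic differentials of any degree. We then prove that the number of primitive active classes of mass at most $L$, in any sector of phases, is asymptotic to $cL^{16g-16}$. The constant $c>0$ is given by the volume of the region where a stable norm equals the modulus of the central charge. In almost every direction of this region the invariants grow exponentially, at a rate given by a concave entropy function. These are the counterparts for cubic differentials of the quadratic growth theorems of Masur and Eskin-Masur.
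\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about counting the finite webs of a holomorphic cubic differential $\varphi$ on a closed Riemann surface $X$ of genus $g\geq2$. Finite webs are graphs made of geodesics of the flat metric of $\varphi$, which meet at angles of $\frac{2\pi}3$ and end at the zeros. They appear when the \emph{spectral network} of Gaiotto-Moore-Neitzke \cite{GMN} degenerates, and they determine the \emph{BPS invariants} $\Omega(\gamma)$, indexed by homology classes of the spectral cover. In physics, these count the BPS states of the class $\mathcal S$ theory of type $A_2$ attached to $X$.

For quadratic differentials the picture is classical. The finite webs are saddle connections and closed geodesics. Masur \cite{Ma1,Ma2} showed that the number of saddle connections of length at most $L$ lies between two multiples of $L^2$, and Eskin-Masur \cite{EM} obtained an asymptotic formula for almost every differential. The consequences for BPS spectra are drawn in \cite{KNTZ}.

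For cubic differentials a web may have any number of vertices, the network on a closed surface is typically dense, and there is no action of $\mathrm{SL}(2,\R)$. The available results concern particular examples. Kidwai-Tahar found the BPS structure of polynomial differentials of degree at most $3$ \cite{KT1}, and the networks of the $T_3$ differential \cite{KT2}. Exponential growth of $\Omega$ was discovered by Galakhov-Longhi-Mainiero-Moore-Neitzke \cite{GLMMN} in certain regions of the pure $\mathrm{SU}(3)$ theory (see also \cite{Mai}), and by Hollands-Neitzke \cite{HN} along certain rays of the $T_3$ theory. Athreya-Aulicino-Richman \cite{AAR} counted tripods on a torus, as a first case of the problem of counting finite webs of bounded length.

Here we treat generic holomorphic cubic differentials in every genus. We reduce the invariants of primitive classes to a count of trees. We then determine which of these classes are active, up to a set of density zero, and how fast their invariants grow.

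\subsection{Motivation/Applications}

\paragraph{Wild BPS spectra.}
The examples of \cite{GLMMN} come from a Kronecker quiver, and concern a sublattice of rank two. We find that on a closed surface, exponential growth occurs for every generic $\varphi$, in every sector of phases, and on a positive proportion of the whole charge lattice. Our entropy function is the analogue of the one proposed by Douglas for Kronecker moduli spaces, see \cite{We}.

\paragraph{Soliton data.}
The networks of \cite{KT1,KT2} are defined without multiplicities. As noted in \cite{KT2}, some of their walls and webs might therefore have to be discarded. We show that every soliton contributes with a sign depending only on its wall, and every tree of a primitive class with a sign depending only on the class.

\paragraph{Calibrated cycles.}
Finite webs are analogues of special Lagrangian submanifolds. They minimize length in their homology class, which gives a necessary condition for a class to be active. We show that this condition, even after relaxing it to real coefficients, is asymptotically sufficient.

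\subsection{Main results}

Suppose that $\varphi$ has simple zeros. Let $\pi:\Sigma\to X$ be the spectral cover, with its $1$-form $\lambda=\varphi^{1/3}$ and its deck transformation $\tau$ of order three. The charge lattice and central charge are
\[
\Gamma=\ker\big(H_1(\Sigma,\Z)\to H_1(X,\Z)\big),\qquad Z(\gamma)=\int_\gamma\lambda .
\]
The rank of $\Gamma$ is $16g-16$. We call $|Z(\gamma)|$ the \emph{mass} and $\arg Z(\gamma)$ the \emph{phase} of $\gamma$, and we call $\gamma$ \emph{active} if $\Omega(\gamma)\ne0$.

The differential is \emph{generic} if linearly independent classes always have $\R$-linearly independent central charges. Since periods are local coordinates on the stratum \cite{BCGGM}, this excludes only countably many real hypersurfaces.

Let $N(\gamma)$ be the number of immersed geodesic trees of class $\gamma$, with angles $\frac{2\pi}3$ and leaves at the zeros (Definition \ref{def:web}).

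\begin{theorem}\label{thm:trees}
Let $\varphi$ be generic. For every primitive $\gamma\in\Gamma$,
\[
\Omega(\gamma)=(-1)^{\langle\gamma,\tau\gamma\rangle+1}N(\gamma).
\]
The same holds if $\varphi$ has poles, all of order at least three, with $\Gamma$ defined after removing them. In particular it holds for polynomial differentials of any degree.
\end{theorem}

Minimizing length among all cycles in a class defines a \emph{stable norm} $\|\cdot\|_\varphi\geq|Z|$ on $\Gamma_\R=\Gamma\otimes\R$, see Section \ref{sub:cover}. Every active class lies in the closed cone
\[
\K=\{v\in\Gamma_\R : \|v\|_\varphi=|Z(v)|\}.
\]
We normalize volume so that $\Gamma$ has covolume one.

\begin{theorem}\label{thm:count}
Let $\varphi$ be holomorphic and generic, and let $I$ be an interval of phases with nonempty interior. As $L\to\infty$,
\[
\#\{\gamma\text{ primitive and active}: |Z(\gamma)|\leq L,\ \arg Z(\gamma)\in I\}
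\sim\frac{\vol(\K_I)}{\zeta(16g-16)}\,L^{16g-16},
\]
where $\K_I=\{v\in\K:|Z(v)|\leq1,\ \arg Z(v)\in I\}$ has finite positive volume.
\end{theorem}

A phase is \emph{regular} if it is not the phase of any tree. All but countably many phases are regular. We put $P_\vartheta=\{v\in\K:Z(v)=e^{i\vartheta}\}$.

\begin{theorem}\label{thm:entropy}
Let $\varphi$ be holomorphic and generic, and let $\vartheta$ be regular.
\begin{enumerate}
\item[a)] $P_\vartheta$ is a compact convex set with nonempty interior in the affine space $\{Z=e^{i\vartheta}\}$.
\item[b)] There is a concave function $S$ on $P_\vartheta$, positive on its interior, with the following property. If $\gamma_j$ are primitive classes with $|Z(\gamma_j)|\to\infty$ and $\gamma_j/|Z(\gamma_j)|\to v\in\operatorname{int}P_\vartheta$, then
\[
\lim_{j\to\infty}\frac{\log|\Omega(\gamma_j)|}{|Z(\gamma_j)|}=S(v).
\]
\end{enumerate}
\end{theorem}

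\begin{corollary}\label{cor:growth}
In the setting of Theorem \ref{thm:count}, there are $c,C>0$ such that for large $L$ the sum of $|\Omega(\gamma)|$ over the primitive classes of mass at most $L$ and phase in $I$ lies between $e^{cL}$ and $e^{CL}$.
\end{corollary}

Several ingredients have precedents. Our webs are locally the honeycombs of Knutson-Tao \cite{KnT}, from whom we take the relation to convex functions and the sliding of loops; tree honeycombs appear in \cite{BCDLT}. The rounding in Section \ref{sec:honey} is modelled on tropical theta functions \cite{MZ}. The definition of $S$ and the proof of its concavity follow Quint's growth indicator for discrete groups \cite{Qu}. A related positivity of Stokes factors at the zeros of a cubic differential is used in \cite{LTW}, and Theorem \ref{thm:trees} agrees with the localization picture proposed in \cite{BLR}.

We do not determine the invariants of non-primitive classes, which form a proportion $1-1/\zeta(16g-16)<2\cdot10^{-5}$ of the lattice. We also do not know whether every primitive class in $\K$ is active.

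\section{Flat geometry of cubic differentials}

Unless stated otherwise, $\varphi$ is holomorphic with simple zeros. The letter $C$ denotes constants that may change from line to line.

\subsection{Flat structure}

Let $X^*$ be the complement of the zeros, and let $\lambda_j=e^{2\pi ij/3}\lambda_0$, $j\in\Z/3$, be the local cube roots of $\varphi$. The six forms $\lambda_{ij}=\lambda_i-\lambda_j$ are the \emph{roots}. A root is \emph{positive} if $j=i+1$ and \emph{negative} otherwise. The roots span a local system of lattices $\Lambda$ on $X^*$, whose monodromy preserves signs.

We scale the flat metric so that the roots have norm one, and write $\ell$ for length. Each zero has angle $\frac{8\pi}3$, so the universal cover $\widetilde X$ is $\mathrm{CAT}(0)$. Fix $r_0>0$ much smaller than the systole and the distances between zeros. A point is \emph{thick} if its distance from the zeros is at least $r_0$.

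\subsection{Spectral cover}\label{sub:cover}

A \emph{chain} is a finite sum of oriented arcs with interiors in $X^*$, each labelled by a root. Reversing both the orientation and the label of an arc does not change the chain. It is a \emph{cycle} if it has no boundary in $X^*$.

An arc labelled $\lambda_{ij}$ lifts to $\Sigma$ as its copy on sheet $i$ minus its copy on sheet $j$. The sequence $0\to\Lambda\to\pi_*\Z\to\Z\to0$ shows that lifting maps the Borel-Moore group $H_1^{BM}(X^*,\Lambda)$ onto $\Gamma$, with kernel of order three. In particular $H^1(X^*,\Lambda_\R)\cong\Gamma_\R$.

Fix a norm $\|\cdot\|$ on $\Gamma_\R$. Fix also a closed $\Gamma_\R$-valued $1$-form $\eta$ on $\Sigma$, vanishing near the ramification points, whose period map is the projection $H_1(\Sigma,\R)\to\Gamma_\R$ along the $\tau$-invariant classes. The \emph{charge} of a chain $c$ is $[c]=\int_c\eta$, where we integrate over the lift. For a cycle, this is its class in $\Gamma$. The form $Z\circ\eta-\lambda$ is exact. So if the boundary of $c$ in $X^*$ consists of $k$ points weighted by roots, then
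\begin{equation}\label{eq:charge}
\|[c]\|\leq C\ell(c),\qquad \Big|Z([c])-\int_c\lambda\Big|\leq Ck .
\end{equation}
The stable norm is the norm on $\Gamma_\R$ given for $\gamma\in\Gamma$ by
\[
\|\gamma\|_\varphi=\lim_{n\to\infty}\frac1n\inf\{\ell(c): c\text{ a cycle},\ [c]=n\gamma\}.
\]

\subsection{Trajectories}

A \emph{trajectory} of phase $\vartheta$ is a labelled arc whose label $\alpha$ and unit tangent vector $v$ satisfy $\alpha(v)=e^{i\vartheta}$. Its sign is that of $\alpha$. Up to a shift of the phase by $\frac\pi2$, these are the real trajectories of \cite{KT1}. Eight of them, the \emph{prongs}, leave each zero.

\begin{lemma}\label{lem:cross}
Suppose there is no saddle connection of phase $\vartheta$. There is $T$ such that, at every phase close enough to $\vartheta$, any two trajectories of length $T$ and of the same sign cross at an angle of $\frac{2\pi}3$.
\end{lemma}

\begin{proof}
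Trajectories of one sign lift to the orbits of a directional flow on the translation surface $(\Sigma,\lambda)$. A directional flow without saddle connections is minimal \cite{MT}. So the lift of an infinite trajectory of phase $\vartheta$ crosses the $\tau$-image of any other orbit, and this projects to a crossing of the required kind.

If the lemma fails, take a limit of pairs of non-crossing trajectories, with lengths tending to infinity and phases tending to $\vartheta$. Each limit path meets a zero at most once, so it contains an infinite trajectory. These two trajectories cross transversally, hence so do the approximating ones.
\end{proof}

\section{Finite webs and their deformations}

\subsection{Trees and solitons}

\begin{definition}\label{def:web}
A \emph{web} of phase $\vartheta$ is a map to $X$, up to reparametrization, from a finite graph with vertices of valence one or three (circle components are allowed), such that:
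\begin{itemize}
\item every edge is a nonconstant trajectory of phase $\vartheta$;
\item every trivalent vertex lies in $X^*$, and its three edges make angles of $\frac{2\pi}3$.
\end{itemize}
Edges may cross and overlap. A univalent vertex is a \emph{leaf} if it lies at a zero, and a \emph{free end} otherwise. A connected acyclic web is a \emph{tree} if it has no free end, and a \emph{soliton} if it has exactly one.
\end{definition}

The outgoing labels at a trivalent vertex sum to zero. Hence a web $W$ is a chain with boundary at its univalent vertices, and $\int_W\lambda=e^{i\vartheta}\ell(W)$. In particular the class of a tree lies in $\K$.

Let $m(\vartheta)$ be the infimum of the lengths of trees of phase $\vartheta$, so that $m(\vartheta)=\infty$ at regular phases. The edge at the free end of a soliton can be prolonged as long as the total length stays below $m(\vartheta)$. If $\varphi$ is generic and $\gamma$ is primitive of phase $\vartheta$, every tree of that phase has class a positive multiple of $\gamma$. Thus
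\begin{equation}\label{eq:min}
m(\vartheta)\geq|Z(\gamma)| .
\end{equation}

\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item[a)] A web with $p$ leaves and $k$ free ends has length at least $r_0(p-k)$.
\item[b)] A soliton is determined by its length, its graph, and the prongs at the leaves of a lift to $\widetilde X$.
\item[c)] There are at most $e^{C(L+1)}$ solitons of length $L$ at each phase, and at most $e^{C(L+1)}$ trees of length at most $L$ at all phases together.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Restrict the web to the disk of radius $r<r_0$ about a zero. The distance to the zero is convex along each edge, so its outward derivatives at the two ends have nonnegative sum. Add these over all edges. A trivalent vertex contributes $0$, a leaf contributes $-1$, and a free end or a point of the boundary circle contributes at most $1$. So the circles of radius $r$ about the zeros are met at least $p-k$ times in total. Integrate over $r$.

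b) Two trajectories in $\widetilde X$ cross at most once. The vertices are therefore determined one after another, starting from the leaves.

c) By a) there are $p\leq C(L+1)$ leaves, and so exponentially many planar graphs. Walking around the graph, the distances $d_i$ in $\widetilde X$ between consecutive leaves have sum at most $2L$. There are exponentially many choices for the integers $\lceil d_i\rceil$, and at most $e^{C(d_i+1)}$ choices for each successive prong. Now apply b). Trees of a fixed phase are counted in the same way, and by \eqref{eq:charge} only polynomially many phases occur.
\end{proof}

\subsection{Degenerations}

In a limit of webs with a fixed graph and bounded length, edges may collapse or pass through zeros. Suppose that no edge at a free end collapses. We turn the limit into a web of the same length and charge by the following \emph{moves}, performed in this order.
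\begin{enumerate}
\item[i)] Delete a connected component of the preimage of the zeros, other than a single original leaf. The adjacent edges now end in leaves.
\item[ii)] Delete an edge collapsed at a point of $X^*$. If the other outgoing labels at one of its vertices are $\beta,\beta'$, then at the other they are $-\beta,-\beta'$. Join $\beta$ to $-\beta$ and $\beta'$ to $-\beta'$, and discard constant circles.
\end{enumerate}

\begin{lemma}\label{lem:moves}
Suppose the graph is connected and acyclic with $k\geq1$ free ends, and the limit has phase $\vartheta$ and length less than $m(\vartheta)$. Then at most $k-1$ moves occur.
\end{lemma}

\begin{proof}
We claim that each move increases the number of components minus the number of free ends. This is clear for ii), and for i) if the deleted set is a free end or has at least two adjacent edges. In the remaining case, the deleted set is a limit of solitons with at least two leaves and length tending to zero. This contradicts Lemma \ref{lem:finite}a).

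The difference starts at $1-k$. At the end it is at most $0$, because a component without free ends would be a tree shorter than $m(\vartheta)$.
\end{proof}

The vertices of a soliton are transverse crossings, so a soliton deforms, with constant length, when the phase varies slightly. The converse also holds.

\begin{corollary}\label{cor:stable}
Let $L<L'<m(\vartheta)$. For $\vartheta'$ close enough to $\vartheta$, every soliton of phase $\vartheta'$ and length at most $L$ prolongs to the deformation of a soliton of phase $\vartheta$ and length $L'$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:finite}c), $m(\vartheta')>L'$ near $\vartheta$, so we can prolong to length $L'$. Any sequence of these prolongations with $\vartheta'\to\vartheta$ has a convergent subsequence with a fixed graph. Its limit is a soliton by Lemma \ref{lem:moves}, and we conclude by Lemma \ref{lem:finite}b).
\end{proof}

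\subsection{Sliding}

Let $P$ be an oriented simple loop in the graph of a web, or a simple path between two free ends. To \emph{slide} $P$ is to move each of its edges to the left, parallel to itself, at unit speed. The free ends of $P$ move perpendicularly to their edges.

Each vertex of $P$ then moves along the line of its third edge. At that vertex, the two edges of $P$ each gain length at rate $\pm1/\sqrt3$, and the third edge at rate $\mp2/\sqrt3$. So we obtain webs of constant length, until an edge collapses or $P$ meets a zero.

\begin{lemma}\label{lem:loops}
Sliding a loop ends in finite time. For every web with one free end, there is an acyclic web of the same phase and charge, whose only free end has the same position and label.
\end{lemma}

\begin{proof}
Suppose sliding never ends. The lengths of the edges are positive affine functions of time with constant sum, so they are constant. Then $P$ is straight or turns alternately left and right, and it sweeps out an isometrically immersed half-plane in $X^*$. This is impossible, since every point is within $\operatorname{diam}X$ of a zero.

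For the second statement, slide a loop in a direction in which the edge at the free end does not shrink, and then perform the moves. The charge is unchanged. Either the number of trivalent vertices drops, or it stays the same and the loop is cut at a zero, which lowers the first Betti number. So the process terminates.
\end{proof}

\begin{lemma}\label{lem:two}
Let $Q$ be a connected acyclic web of phase $\vartheta$ with two free ends and $\ell(Q)+C<m(\vartheta)$. By prolonging and sliding over bounded distances, followed by at most one move, $Q$ becomes one or two solitons. Their total length and charge differ from those of $Q$ by at most $C$, and the move deletes at most two leaves.
\end{lemma}

\begin{proof}
Put $D=2\operatorname{diam}X$ and prolong both ends by $2D$. If an end reaches a zero, we have a soliton. Otherwise slide the path joining the ends. Up to time $D$ the two end edges stay longer than $D$. Since $X^*$ contains no isometrically immersed closed square of side $D$, sliding stops by that time.

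By Lemma \ref{lem:moves} exactly one move occurs, and it leaves at most two components. A set deleted by move i) is thus a free end, or a limit of webs with two free ends and length tending to zero. By Lemma \ref{lem:finite}a) it contains at most two leaves.
\end{proof}

\section{BPS invariants from spectral networks}

\subsection{GMN construction}

We recall the construction of \cite{GMN}, see also \cite[\S2]{GLMMN}, in untwisted form. To each relative homology class $a$ of paths on $\Sigma$ one attaches a variable $X_a$, and these multiply by concatenation.

Choose a spin structure on $X$. As the ramification indices are odd, it induces a $\tau$-invariant spin structure on $\Sigma$, with quadratic refinement $\sigma$. The twisted characters are $x_\gamma=\sigma(\gamma)X_\gamma$. For $\gamma\in\Gamma$ we have $\gamma+\tau\gamma=-\tau^2\gamma$, so
\begin{equation}\label{eq:sigma}
\sigma(\gamma)=\sigma(\gamma+\tau\gamma)=(-1)^{\langle\gamma,\tau\gamma\rangle}.
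\end{equation}

As in \cite{Ne,KT1}, the network $\mathcal W_\vartheta$ starts from the eight prongs of each zero, and a trajectory is born wherever two of the same sign cross. It is therefore swept out by the free ends of solitons. A soliton $a$ arriving at a point with label $\lambda_{ij}$ lifts to a relative cycle from sheet $j$ to sheet $i$, so $X_a$ is a multiple of the matrix unit $E_{ij}$.

At a regular phase, crossing a trajectory from right to left multiplies parallel transport by a factor $1+\sum\mu(a)X_a$. The coefficients $\mu$ are determined by requiring the transport to be flat. All identities are read modulo terms of length at least $L$, for each $L$. By Lemma \ref{lem:finite} they then involve only a finite network.

Now let $\varphi$ be generic and $\gamma$ primitive of phase $\vartheta$, and let regular phases tend to $\vartheta$ from one side. A double trajectory $p$ of the limit network carries two opposite factors. Let $Q(p)$ be the nontrivial diagonal entry of the transport across $p$. The BPS invariants are defined by
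\begin{equation}\label{eq:GMN}
Q(p)=\prod_{k\geq1}(1-x_{k\gamma})^{\alpha_k(p)},\qquad
\Big[\sum_p\alpha_k(p)\,p\Big]=\Omega(k\gamma)\,k\gamma .
\end{equation}

\subsection{Absence of cancellations}

\begin{proposition}\label{prop:positive}
At a regular phase, the factor at a point of a trajectory of sign $\epsilon=\pm1$ is $1+\epsilon\sum_aX_a$, where $a$ runs over the solitons arriving at that point along the trajectory.
\end{proposition}

\begin{proof}
In counterclockwise order, the six directions have labels $01,21,20,10,12,02$.

First consider a zero. Trivialize the three sheets by vectors $b_0,b_1,b_2$, using paths to the ramification point. The eight prongs carry factors $U_0=1+c_0E_{01}$, $U_1=1+c_1E_{21}$, \dots, $U_7=1+c_7E_{21}$. Flatness reads
\[
\Pi\,U_7\cdots U_0=1,\qquad\text{where }\Pi b_j=b_{j+1}.
\]
In the basis $(b_2,b_0,b_1)$, the matrix $U_2U_1U_0$ is upper unipotent and $U_5U_4U_3$ is lower unipotent. So the first two leading principal minors of $(U_7U_6)^{-1}\Pi^{-1}$ must equal $1$. These minors are $-c_7$ and $c_6$. By cyclic symmetry, the only possible solution is $c_k=(-1)^k$. It is a solution, since then $\Pi\,U_7\cdots U_0=(\Pi\,U_1U_0)^4$, and $\Pi\,U_1U_0$ has characteristic polynomial $(t-1)(t^2+1)$.

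Next consider a point of $X^*$. Since there are no trees, the solitons arriving there include no opposite pair and no triple at mutual angles $\frac{2\pi}3$. So their directions lie among three consecutive ones. Let $V_0,V_1,V_2$ be the incoming factors in counterclockwise order, and $V_k'$ the outgoing ones. Flatness reads $V_2'V_1'V_0'=V_0V_1V_2$. Hence $V_0'=V_0$ and $V_2'=V_2$, and the two cases are
\begin{align*}
V_0=1+AE_{01},\quad V_2=1+BE_{20}:&\qquad V_1'=V_1-ABE_{21},\\
V_0=1-AE_{21},\quad V_2=1-BE_{10}:&\qquad V_1'=V_1+ABE_{20}.
\end{align*}
In each case the new term counts the solitons born at this point, with the sign of the middle trajectory. The result follows by induction on the number of leaves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
The two factors on $p$ are $1+\epsilon A$ and $1-\epsilon B$, where $A$ and $B$ count solitons in opposite directions. They are crossed in opposite senses, so one is inverted, and $Q(p)=1+AB$.

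The coefficient of $X_\gamma$ involves only solitons shorter than $|Z(\gamma)|$. By \eqref{eq:min} and Corollary \ref{cor:stable}, these are exactly the solitons of phase $\vartheta$. A pair of opposite solitons of total class $\gamma$ is a tree of class $\gamma$ with a marked point. So $-\sigma(\gamma)\alpha_1(p)$ is the total multiplicity with which trees of class $\gamma$ run along $p$. Therefore
\[
\sum_p\alpha_1(p)\,p=-\sigma(\gamma)\sum_{[T]=\gamma}T,
\]
and we conclude by \eqref{eq:sigma} and \eqref{eq:GMN}.

If there are poles of order at least three, the flat surface is still complete and nonpositively curved, and solitons of bounded length stay in a compact set. So the finiteness in Lemma \ref{lem:finite}, Lemma \ref{lem:moves} and Corollary \ref{cor:stable} remain valid, and the proof is the same.
\end{proof}

\begin{remark}
An embedded saddle connection between distinct zeros has $\langle\gamma,\tau\gamma\rangle=\pm1$ and contributes $1$. A cylinder of simple closed geodesics bounded by two saddle connections has $\langle\gamma,\tau\gamma\rangle=0$ and contributes $-2$. These are the values found in \cite{GMN}.
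\end{remark}

\section{Honeycombs on closed flat surfaces}\label{sec:honey}

In this section we construct webs with an exactly prescribed charge. We first represent the charge by a diffuse web, which is locally the Hessian of a convex function. We then round that function to a piecewise affine one.

\subsection{Rounding}

Fix $\vartheta$, and identify $\Lambda$ with a lattice of real covectors by $\alpha\mapsto\operatorname{Im}(e^{-i\vartheta}\alpha)$. The positive roots become unit covectors $n_1,n_2,n_3$ with sum zero. An affine function is \emph{integral} if its differential lies in $\Lambda$.

A chain defines a $\Lambda_\R$-valued current, that is, a distributional $2$-tensor. In flat coordinates with $e^{-i\vartheta}\alpha=dx_1+i\,dx_2$, the trajectory $\{x_2=0\}$ is $\Hess x_2^+$, where $x_2^+=\max(x_2,0)$.

\begin{lemma}\label{lem:round}
Let $u$ be continuous on a closed Euclidean disk $D$ of radius $r$, with $\Hess u=\sum f_j\,n_j\otimes n_j$ for measures $f_j\geq M$. Let $\hat u$ be the supremum of the integral affine functions below $u$. If $Mr$ is large enough, the following hold on the concentric disk of radius $r/2$.
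\begin{enumerate}
\item[a)] The value $\hat u(z)$ depends only on the restriction of $u$ to the disk of radius $2/M$ about $z$.
\item[b)] The current $\Hess\hat u$ is a finite sum of trajectories of phase $\vartheta$.
\item[c)] If $u-x_2^+$ is convex, then $\widehat{u+x_2^+}=\hat u+x_2^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u^*(p)=\max_{y\in D}(p\cdot y-u(y))$. Since $\Hess u\geq M$, the maximizer $y(p)=\nabla u^*(p)$ is $\frac1M$-Lipschitz in $p$. Fix $z$ and put $G(p)=u(z)+u^*(p)-p\cdot z$. Then $u(z)-\hat u(z)=\min_\Lambda G$. For a subgradient $q$ of $u$ at $z$ we have
\[
\tfrac M2|z-y(p)|^2\leq G(p)\leq\tfrac1{2M}|p-q|^2 .
\]
So the minimizers of $G|_\Lambda$ lie in the convex set $E=\{G\leq\frac1{2M}\}$, on which $|y(p)-z|\leq\frac1M$. They correspond to affine functions supporting $u$ within $\frac1M$ of $z$. This proves a), and shows that only finitely many slopes occur.

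For b), suppose first that $u$ is smooth. Where $y(p)$ is interior, $\Hess u^*$ is the inverse of $\Hess u$. It is therefore a positive multiple of $\sum f_j\,v_j\otimes v_j$, where $v_j$ is a unit vector in the kernel of $n_j$. Hence $\Hess u^*(n_i,n_j)\leq0$ for $i\neq j$, and
\[
G(p)+G(p+n_i+n_j)\leq G(p+n_i)+G(p+n_j)
\]
within a bounded distance of $E$. By mollification, these inequalities hold for general $u$. They say that the piecewise affine interpolation of $G|_\Lambda$ on the equilateral triangulation is convex on $E$.

If the segment between two minimizers is not parallel to any $n_j$, it crosses the interior of a triangle. All three vertices of that triangle are then minimizers. But along an edge of the corner locus of $\hat u$, the minimizers are collinear. So the jump of $d\hat u$ across the edge is an integer multiple of some $n_j$. Since $\hat u$ is convex, b) follows.

In c), the inequality $\geq$ is clear. Write $u=u_0+x_2^+$, and let $l\leq u_0+2x_2^+$ be integral affine. By the minimax theorem, $l\leq u_0+sx_2$ for some $s\in[0,2]$. If $s\leq1$ then $l\leq u$, and if $s\geq1$ then $l-x_2\leq u$. In both cases $l\leq\hat u+x_2^+$.
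\end{proof}

\subsection{Webs of prescribed charge}

The parallel tensor
\[
\Theta_0=\frac1{3\operatorname{Area}X}\sum_jn_j\otimes n_j
\]
is a closed current. It lifts to a multiple of the form $\operatorname{Im}(e^{-i\vartheta}\lambda)$ on $\Sigma$. Its class $\rho_\vartheta\in\Gamma_\R$ depends continuously on $\vartheta$, and $Z(\rho_\vartheta)=e^{i\vartheta}$.

\begin{proposition}\label{prop:honey}
There are $\delta,R>0$, independent of $\vartheta$, with the following property. Let $c$ be a chain whose boundary in $X^*$ is a single thick point $x$ weighted by a root $\alpha$. Suppose that
\[
\int_c\lambda\in e^{i\vartheta}\R\qquad\text{and}\qquad\|[c]-t\rho_\vartheta\|\leq\delta t\quad\text{for some }t\geq R .
\]
Then there is a web of phase $\vartheta$ and charge $[c]$ whose only free end arrives at $x$ with label $\alpha$.
\end{proposition}

\begin{proof}
The triple $(x,\alpha,\vartheta)$ ranges over a compact set, and the constants below are uniform.

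\emph{Step 1: a diffuse web.} Use the flat coordinates of $\alpha$ centred at $x$, and let $h$ be the trajectory $\{x_2=0,\ x_1\leq0\}$. Put
\[
w=\frac{x_2}{2\pi}\arg(x_1+ix_2),\qquad\arg\in(-\pi,\pi].
\]
This function is Lipschitz, and $\Hess w=h-\Xi$, where $\Xi$ is symmetric, locally integrable, and smooth away from $x$. Thus $\Xi$ has the same boundary as $h$. Let $\psi\geq0$ be a cutoff supported within $r_0/2$ of $x$ and equal to $1$ within $r_0/4$ of $x$. Consider
\[
\Theta=t\Theta_0+\psi\,\Xi+\Hess\big(\psi\cdot(w+x_2^+)\big)+\Theta_1,
\]
where $\Theta_1$ is smooth and vanishes on a fixed neighborhood of the zeros.

The monodromy of $\Lambda_\R$ around a zero has no invariant vector. Hence $H^2_c(X^*,\Lambda_\R)=0$ and $H^1_c(X^*,\Lambda_\R)\cong\Gamma_\R$. The first fact lets us choose $\Theta_1$ so that $\Theta-c$ is closed, and the second so that it is exact. The $C^1$-norm of $\Theta_1$ is at most $C(1+\delta t)$.

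All terms except $\Theta_1$ are symmetric. The antisymmetric part of $\Theta_1$ is therefore a smooth compactly supported $2$-form with integral
\[
\pm\operatorname{Im}\Big(e^{-i\vartheta}\int_\Theta\lambda\Big)=\pm\operatorname{Im}\Big(e^{-i\vartheta}\int_c\lambda\Big)=0 .
\]
So it has a primitive which vanishes on a fixed neighborhood of the zeros and satisfies the same $C^1$ bound. Regard this primitive as a section of $\Lambda_\R$, and correct $\Theta_1$ by its derivative. Now $\Theta$ is symmetric, and $\Theta-c$ is still exact. Expanding the Hessian gives
\[
\Theta=t\Theta_0+\psi\cdot(h+\Hess x_2^+)+O(1+\delta t),
\]
where the error is a bounded symmetric tensor vanishing near the zeros. For small $\delta$ and large $R$, all three coefficients of $\Theta$ in the basis $n_j\otimes n_j$ are at least $t/C$. The same holds for $\Theta-h$ near $x$.

\emph{Step 2: potentials.} Write $\Theta-c=dG$ on $X^*$. On a disk not containing $x$ we have $c=dF$, where $F$ is $\Lambda$-valued and unique up to a constant in $\Lambda$. Since $\Theta=d(F+G)$ is symmetric, $F+G$ is the differential of a function $u$. So $\Theta=\Hess u$, and the local functions $u$ differ by \emph{integral} affine functions.

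Near $x$, apply the same argument to $c-h$. We obtain $u$ with $\Hess u=\Theta-h$, and $u-x_2^+$ is convex. Up to integral affine functions, the neighboring potentials equal $u+x_2^+$ along $h$, and $u$ elsewhere.

\emph{Step 3: rounding.} Outside small fixed disks about the zeros, Lemma \ref{lem:round} applies for large $R$. By its parts a) and c), the local functions $\hat u-u$ glue together.

Near a zero, $u$ is a quadratic polynomial in the developed coordinate, and rotation by $\frac{2\pi}3$ changes it by an integral affine function. Round this polynomial on the whole plane. Then $\hat u-u$ is invariant under the rotation, so it defines a function on the cone. By a), this agrees with the function already constructed.

By Lemma \ref{lem:round}b), $W=\Theta+\Hess(\hat u-u)$ is a finite sum of trajectories. It has the same boundary and charge as $c$. Finally, a collection of roots with sum zero splits into opposite pairs and triples of the same sign with sum zero. Applying this at each vertex, after setting $h$ aside at $x$, parametrizes $W$ as a web with one free end.
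\end{proof}

\begin{corollary}\label{cor:complete}
Let $\varphi$ be generic, $\gamma$ primitive of phase $\vartheta$, and $a$ a soliton of phase $\vartheta$ with a thick free end. If $\|\gamma-[a]-t\rho_\vartheta\|\leq\delta t$ for some $t\geq R$, then $a$ is part of a tree of class $\gamma$.
\end{corollary}

\begin{proof}
Subtract $a$ from a cycle of class $\gamma$, and apply Proposition \ref{prop:honey} and Lemma \ref{lem:loops}. Gluing the result to $a$ gives a union of trees of phase $\vartheta$ and total class $\gamma$. By \eqref{eq:min} it is a single tree.
\end{proof}

\section{Application: the entropy of solitons}

Throughout this section $\vartheta$ is a fixed regular phase, and constants may depend on it. For a positive integer $n$, let $\Sol_n(\vartheta')$ be the set of solitons of phase $\vartheta'$ and length $n$. Put $A_\vartheta=\{v\in\Gamma_\R:Z(v)=e^{i\vartheta}\}$.

\begin{definition}
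The \emph{entropy} of $v\in A_\vartheta$ is
\[
S(v)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log\#\Big\{a\in\Sol_n(\vartheta):\Big\|\frac{[a]}n-v\Big\|<\varepsilon\Big\}\ \in\{-\infty\}\cup[0,C].
\]
\end{definition}

The function $S$ is upper semicontinuous. By \eqref{eq:charge}, the points $[a]/n$ are bounded and lie within $C/n$ of $A_\vartheta$. In particular $\{S\geq0\}$ is compact.

\subsection{Merging solitons}

\begin{lemma}\label{lem:merge}
Let $\vartheta'$ be close enough to $\vartheta$, and let $F_i\subset\Sol_{n_i}(\vartheta')$ for $1\leq i\leq k$, with $\sum n_i+Ck<m(\vartheta')$. The elements of any tuple $(a_i)\in\prod F_i$ can be joined into a soliton of integer length by adding edges of total length at most $Ck$. This produces at least $C^{-k}\prod|F_i|$ distinct solitons.
\end{lemma}

\begin{proof}
If two solitons end with the same sign, prolong them until they cross as in Lemma \ref{lem:cross}, and add the edge born there. If their signs differ, first merge the second with a prong of its own sign, which reverses that sign. Finally, prolong to an integer length.

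Given the result and the length of the second soliton, the pair is recovered up to boundedly many choices: one cuts two edges near the free end, at points giving integer lengths. Now merge $a_1,\dots,a_k$ successively.
\end{proof}

\begin{proposition}\label{prop:concave}
The function $S$ is concave, and it is positive somewhere.
\end{proposition}

\begin{proof}
Let $S(v_1),S(v_2)\geq0$, $0<s<1$ and $\varepsilon>0$. Choose $n_i>1/\varepsilon$ and nonempty sets $F_i\subset\Sol_{n_i}(\vartheta)$ with $|F_i|\geq e^{n_i(S(v_i)-\varepsilon)}$, whose charges are within $\varepsilon n_i$ of $n_iv_i$. For large $L$, merge $\lfloor sL/n_1\rfloor$ elements of $F_1$ and $\lfloor(1-s)L/n_2\rfloor$ elements of $F_2$. This gives at least
\[
\exp\big(L(sS(v_1)+(1-s)S(v_2)-C\varepsilon)\big)
\]
solitons, of length $L+O(\varepsilon L)$ and charge $L(sv_1+(1-s)v_2)+O(\varepsilon L)$. Only $O(L)$ lengths occur, so concavity follows.

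Prolongation injects $\Sol_n(\vartheta)$ into $\Sol_{n+1}(\vartheta)$, and merging gives solitons with arbitrarily many leaves. So $|\Sol_n(\vartheta)|\to\infty$. Fix $n$ for which this number exceeds twice the constant of Lemma \ref{lem:merge}. That lemma then gives $2^k$ solitons of integer length at most $k(n+C)$. By compactness, $S$ is positive somewhere.
\end{proof}

Call a linear form $\xi$ on $\Gamma_\R$ a \emph{majorant} if $\xi>S$ on $A_\vartheta$. By concavity and semicontinuity,
\begin{equation}\label{eq:dual}
S(v)=\inf\{\xi(v):\xi\text{ a majorant}\}.
\end{equation}
For a majorant $\xi$, put
\[
g_n(\vartheta')=\sum_{a\in\Sol_n(\vartheta')}e^{-\xi([a])}.
\]
Covering a large ball in $A_\vartheta$ by finitely many small ones shows that $g_n(\vartheta)$ decays exponentially.

\subsection{Splitting solitons}

Trees occur only at phases that are not regular. We therefore need to transfer this decay to nearby phases, uniformly in the length.

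\begin{lemma}\label{lem:split}
Let $n$ be large and $n<m(\vartheta')$. To each $a\in\Sol_n(\vartheta')$ one can assign at most four solitons $a_i\in\Sol_{n_i}(\vartheta')$ with
\[
n_i\leq\frac n2+C,\qquad\sum n_i\geq n,\qquad\Big\|\sum[a_i]-[a]\Big\|\leq C,
\]
in such a way that each tuple is assigned at most $n^C$ times.
\end{lemma}

\begin{proof}
Walk from the free end, always entering a branch of length greater than $n/2$, for as long as possible. Cut at the point reached. This leaves at most two solitons and a web with two free ends, each of length at most $n/2$. Apply Lemma \ref{lem:two} to the latter, and prolong all the solitons to integer lengths.

A lift of $a$ to $\widetilde X$ gives lifts of the $a_i$ whose $C$-neighborhoods have connected union. Each neighborhood meets $O(n)$ fundamental domains. So, given the $a_i$, there are polynomially many possibilities for these lifts, up to a common deck transformation. The graph of $a$ and its prongs are then recovered by undoing the cut and at most one move. This requires choosing boundedly many edges and at most two deleted prongs, which again gives polynomially many possibilities. We conclude by Lemma \ref{lem:finite}b).
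\end{proof}

\begin{proposition}\label{prop:upper}
Let $\varphi$ be generic and $\xi$ a majorant. For all primitive $\gamma$ of large mass and of phase close enough to $\vartheta$,
\[
N(\gamma)\leq|Z(\gamma)|^Ce^{\xi(\gamma)} .
\]
\end{proposition}

\begin{proof}
We claim that there is $B\geq1$ such that, for all $\vartheta'$ in a neighborhood of $\vartheta$,
\begin{equation}\label{eq:decay}
g_n(\vartheta')\leq Be^{-\sqrt n}\qquad\text{for all }n<m(\vartheta').
\end{equation}
By Corollary \ref{cor:stable}, for each $n$ we have $g_n(\vartheta')\leq C_1g_{n+1}(\vartheta)$ once $\vartheta'$ is close enough to $\vartheta$. Here $C_1$ does not depend on $n$. Choose $B$ with $C_1g_{n+1}(\vartheta)\leq Be^{-\sqrt n}$ for all $n$.

In Lemma \ref{lem:split} we have $\sum\sqrt{n_i}\geq n/\sqrt{n/2+C}\geq\frac54\sqrt n$ for large $n$. So if \eqref{eq:decay} holds below $n$, then
\[
g_n(\vartheta')\leq n^CB^4e^{-\frac54\sqrt n}\leq Be^{-\sqrt n},
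\]
provided $n\geq n_0$, where $n_0$ does not depend on $\vartheta'$. Now shrink the neighborhood so that \eqref{eq:decay} holds for the finitely many $n<n_0$. This proves the claim.

Cut a tree of class $\gamma$ into at most three solitons of length at most $|Z(\gamma)|/2$, and prolong them to integer lengths. As in Lemma \ref{lem:split}, this assignment is polynomial-to-one and changes the total charge by at most $C$. By \eqref{eq:min} the bound \eqref{eq:decay} applies, and it is summable in $n$.
\end{proof}

\subsection{The domain of the entropy}

A \emph{labelled graph} is a cycle parametrized by a graph as in Definition \ref{def:web}, with leaves at zeros and outgoing labels summing to zero at trivalent vertices. Its edges are arbitrary rectifiable arcs. Every cycle has such a parametrization, by the last step of Proposition \ref{prop:honey}. The moves i) and ii) still make sense.

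\begin{lemma}\label{lem:minimize}
Every cycle of length $L$ is homologous in $\Gamma$ to an acyclic labelled graph of length at most $L$, with at most $CL$ edges, all geodesic.
\end{lemma}

\begin{proof}
Among labelled graphs of this class and of length at most $L$, consider those with the fewest trivalent vertices. We minimize length among them.

Components with no trivalent vertex and zero class can be discarded. By \eqref{eq:charge}, only finitely many graphs then remain. Take a uniform limit of a minimizing sequence, cut it at the zeros, and again discard arcs of zero class. The class is preserved, because $\eta$ vanishes near the ramification points. No trivalent vertex reaches a zero and no edge between such vertices collapses, since a move would then reduce their number. So a minimizer exists.

Its edges are geodesic and meet at angles of $\frac{2\pi}3$. Forgetting the labels, each component is thus a web of some phase. Slide its loops as in Lemma \ref{lem:loops}, carrying the labels along. By minimality of the number of vertices, each slide ends by cutting the loop at a zero. We reach an acyclic graph, and Lemma \ref{lem:finite}a) bounds its number of edges.
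\end{proof}

\begin{proposition}\label{prop:domain}
We have $\{S\geq0\}=P_\vartheta$.
\end{proposition}

\begin{proof}
Joining the free end of a soliton to a zero gives a cycle, at a bounded cost in length. So $S(v)\geq0$ implies $\|v\|_\varphi\leq1$, that is, $v\in P_\vartheta$.

Conversely, let $v\in P_\vartheta$. By \eqref{eq:dual} it suffices to show that $\xi(v)\geq0$ for every majorant $\xi$. Since $g_n(\vartheta)$ is bounded, $\xi([a])\geq-C$ for all solitons of phase $\vartheta$. There are no trees of this phase. So by Lemma \ref{lem:two}, every acyclic web $W$ of phase $\vartheta$ with $k\leq2$ free ends satisfies
\begin{equation}\label{eq:lower}
\xi([W])\geq-C_0k .
\end{equation}

The \emph{defect} $d(c)=\ell(c)-\operatorname{Re}(e^{-i\vartheta}\int_c\lambda)$ is additive and nonnegative, and it vanishes only on sums of trajectories of phase $\vartheta$. As $\|v\|_\varphi=1$, there are cycles $c_j$ of length at most $L_j\to\infty$ with $[c_j]/L_j\to v$. Then $d(c_j)=o(L_j)$. We take them as in Lemma \ref{lem:minimize}, subdivided into $O(L_j)$ edges of length at most one.

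Fix $\varepsilon>0$. Cutting at $O(\varepsilon L_j)$ vertices leaves parts with at most $1/\varepsilon$ edges. Cut also at the branch points of the subforest spanned by these vertices. This at most doubles their number, and now each part $Q$ has $k(Q)\leq2$ free ends. We claim that there is $B$, depending on $\varepsilon$ but not on $j$, such that every part satisfies
\[
\xi([Q])\geq-C_0k(Q)-\varepsilon-B\,d(Q).
\]
Otherwise, since $[Q]$ is bounded, there are parts with $d(Q)\to0$ and $\xi([Q])<-C_0k(Q)-\varepsilon$. A subsequence converges to a limit of zero defect. Prolong its free ends by arbitrarily short trajectories and perform the moves. The result is an acyclic web of phase $\vartheta$ violating \eqref{eq:lower}, which proves the claim.

There are $O(L_j)$ parts, with $O(\varepsilon L_j)$ free ends in total. Summing gives $\xi([c_j])\geq-C\varepsilon L_j-o(L_j)$. Let $j\to\infty$ and then $\varepsilon\to0$.
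\end{proof}

\section{The asymptotic BPS spectrum}

From now on $\varphi$ is generic, so that $|\Omega(\gamma)|=N(\gamma)$ for primitive $\gamma$.

\subsection{BPS invariants}

\begin{proposition}\label{prop:ample}
Every primitive class of large enough mass in the open cone
\[
\mathcal U=\Big\{v\in\Gamma_\R: Z(v)\neq0,\ \Big\|\frac v{|Z(v)|}-\rho_{\arg Z(v)}\Big\|<\frac\delta2\Big\}
\]
is active. In particular $\mathcal U\subset\K$.
\end{proposition}

\begin{proof}
Apply Corollary \ref{cor:complete} with $t=|Z(\gamma)|$, taking for $a$ a prong of length $r_0$. The directions of these classes are dense in $\mathcal U$, and $\K$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Propositions \ref{prop:concave} and \ref{prop:domain}, $P_\vartheta$ is compact and convex. By Proposition \ref{prop:ample}, $\rho_\vartheta$ is an interior point. On $P_\vartheta$ the function $S$ is concave, nonnegative and somewhere positive, so it is positive and continuous on the interior.

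Write $L_j$ and $\vartheta_j$ for the mass and phase of $\gamma_j$. Proposition \ref{prop:upper} and \eqref{eq:dual} give
\[
\limsup_jL_j^{-1}\log N(\gamma_j)\leq S(v).
\]

For the lower bound, take $\kappa>0$ so small that $v'=(v-\kappa\rho_\vartheta)/(1-\kappa)$ lies in $P_\vartheta$. Let $\varepsilon$ be much smaller than $\kappa$ and $\delta\kappa$. Choose $n>1/\varepsilon$ and a nonempty set $F\subset\Sol_n(\vartheta)$ with $|F|\geq e^{n(S(v')-\varepsilon)}$, whose charges are within $\varepsilon n$ of $nv'$. For large $j$, the elements of $F$ deform to distinct solitons of phase $\vartheta_j$.

By \eqref{eq:min}, Lemma \ref{lem:merge} lets us merge $k=\lfloor(1-\kappa)L_j/n\rfloor$ of them, with repetitions allowed. We obtain at least $(|F|/C)^k$ solitons $a$ of integer length, with
\[
\ell(a)\leq(1-\kappa+C\varepsilon)L_j,\qquad\|\gamma_j-[a]-\kappa L_j\rho_{\vartheta_j}\|\leq C\varepsilon L_j .
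\]
Prolonging by at most $2r_0$ makes the free end thick. By Corollary \ref{cor:complete} with $t=\kappa L_j$, each $a$ is part of a tree of class $\gamma_j$. Such a tree has $O(L_j)$ edges, so it contains $O(L_j)$ solitons of integer length. Hence $N(\gamma_j)\geq(|F|/C)^k/(CL_j)$, and
\[
\liminf_jL_j^{-1}\log N(\gamma_j)\geq(1-\kappa)\big(S(v')-C\varepsilon\big).
\]
Let $\varepsilon\to0$ and then $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The upper bound is Lemma \ref{lem:finite}c). For the lower bound, choose a regular $\vartheta$ in the interior of $I$ and $v\in\operatorname{int}P_\vartheta$. Apply Theorem \ref{thm:entropy} to primitive classes within $o(L)$ of $Lv/2$.
\end{proof}

\subsection{Active classes}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Put $r=16g-16$. By M\"obius inversion, the measures $L^{-r}\sum\delta_{\gamma/L}$, summed over primitive $\gamma$, converge vaguely to $\vol/\zeta(r)$.

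The set $\K_I$ lies in the unit ball of the stable norm, and it differs from its closure by a null set. Its volume is positive by Proposition \ref{prop:ample}. Every class being counted lies in $L\K_I$, which gives the upper bound.

The phases that are not regular form a countable set, and the boundary of a convex body has measure zero. So almost every $v\in\K_I$ has $|Z(v)|<1$, has a regular phase $\vartheta$ interior to $I$, and satisfies $v/|Z(v)|\in\operatorname{int}P_\vartheta$. By Theorem \ref{thm:entropy}, such a $v$ has an open neighborhood $O$ such that, for all large $L$, every primitive class in $LO$ is active and is counted. Finitely many of these neighborhoods cover all but an arbitrarily small volume of $\K_I$. This gives the lower bound.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AAR} J.~S.~Athreya, D.~Aulicino and H.~Richman, ``Counting tripods on the torus,'' arXiv:2111.01891.
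\bibitem{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, ``Strata of $k$-differentials,'' \emph{Algebr. Geom.} \textbf{6} (2019).
\bibitem{BLR} S.~Banerjee, P.~Longhi and M.~Romo, ``A-branes, foliations and localization,'' arXiv:2201.12223.
\bibitem{BCDLT} H.~Bercovici, B.~Collins, K.~Dykema, W.~S.~Li and D.~Timotin, ``Intersections of Schubert varieties and eigenvalue inequalities in an arbitrary finite factor,'' \emph{J. Funct. Anal.} \textbf{258} (2010).
\bibitem{EM} A.~Eskin and H.~Masur, ``Asymptotic formulas on flat surfaces,'' \emph{Ergodic Theory Dynam. Systems} \textbf{21} (2001).
\bibitem{GMN} D.~Gaiotto, G.~W.~Moore and A.~Neitzke, ``Spectral networks,'' \emph{Ann. Henri Poincar\'e} \textbf{14} (2013).
\bibitem{GLMMN} D.~Galakhov, P.~Longhi, T.~Mainiero, G.~W.~Moore and A.~Neitzke, ``Wild wall crossing and BPS giants,'' arXiv:1305.5454.
\bibitem{HN} L.~Hollands and A.~Neitzke, ``BPS states in the Minahan-Nemeschansky $E_6$ theory,'' \emph{Comm. Math. Phys.} \textbf{353} (2017).
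\bibitem{KNTZ} S.~Kachru, R.~Nally, A.~Tripathy and M.~Zimet, ``Semiclassical entropy of BPS states in 4d $\mathcal N=2$ theories and counts of geodesics,'' arXiv:1906.11839.
\bibitem{KT1} O.~Kidwai and G.~Tahar, ``Spectral networks for polynomial cubic differentials,'' arXiv:2507.07971.
\bibitem{KT2} O.~Kidwai and G.~Tahar, ``Spectral networks, finite webs, and the $T_3$ cubic differential,'' arXiv:2610.23752.
\bibitem{KnT} A.~Knutson and T.~Tao, ``The honeycomb model of $GL_n(\mathbb C)$ tensor products I,'' \emph{J. Amer. Math. Soc.} \textbf{12} (1999).
\bibitem{LTW} J.~Loftin, A.~Tamburelli and M.~Wolf, ``Limits of cubic differentials and buildings,'' arXiv:2208.07532.
\bibitem{Mai} T.~Mainiero, ``Algebraicity and asymptotics: an explosion of BPS indices from algebraic generating series,'' arXiv:1606.02693.
\bibitem{Ma1} H.~Masur, ``Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential,'' in \emph{Holomorphic functions and moduli I}, Springer, 1988.
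\bibitem{Ma2} H.~Masur, ``The growth rate of trajectories of a quadratic differential,'' \emph{Ergodic Theory Dynam. Systems} \textbf{10} (1990).
\bibitem{MT} H.~Masur and S.~Tabachnikov, ``Rational billiards and flat structures,'' in \emph{Handbook of dynamical systems} 1A, North-Holland, 2002.
\bibitem{MZ} G.~Mikhalkin and I.~Zharkov, ``Tropical curves, their Jacobians and theta functions,'' \emph{Contemp. Math.} \textbf{465} (2008).
\bibitem{Ne} A.~Neitzke, ``Integral iterations for harmonic maps,'' arXiv:1704.01522.
\bibitem{Qu} J.-F.~Quint, ``Divergence exponentielle des sous-groupes discrets en rang sup\'erieur,'' \emph{Comment. Math. Helv.} \textbf{77} (2002).
\bibitem{We} T.~Weist, ``Localization in quiver moduli spaces,'' \emph{Represent. Theory} \textbf{17} (2013).
\end{thebibliography}

\end{document}
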